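\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumitem}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\vphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\out}{\mathrm{Out}(F_r)}
\newcommand{\fN}{\mathfrak N}
\newcommand{\mB}{\mathcal B}
\newcommand{\mG}{\mathcal G}
\newcommand{\mT}{\mathcal T}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{The Generic Stratum and the Prime Geodesic Theorem for Outer Space}
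\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every rank $r\ge3$, what almost every closed geodesic in the quotient of Outer space looks like when geodesics are counted by length. Here closed geodesics are conjugacy classes of fully irreducible elements of $\out$. Almost all of them have one explicit normal form and one ideal Whitehead graph. Their stratum is not the principal stratum, and they lie entirely in the thin part. We also find the number of closed geodesics of length at most $L$ up to a factor $1+o(1)$. This is the Outer space counterpart of the theorem of Eskin and Mirzakhani.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface $S$ of genus $g\ge2$. Each closed Teichm\"uller geodesic in the moduli space of $S$ comes from a conjugacy class of pseudo-Anosov mapping classes, and its length is the logarithm of the stretch factor. The singularities of the invariant foliations place the geodesic in a stratum. The principal stratum, where every singularity has three prongs, is generic in two senses. Gadre and Maher \cite{GM} proved that suitable random walks land in it. It also carries almost all closed geodesics when these are counted by length.

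\begin{thm}[Eskin--Mirzakhani \cite{EM}, Eskin--Mirzakhani--Rafi \cite{EMR}]\label{t:EM}
Let $h=6g-6$. The number of closed Teichm\"uller geodesics of length at most $L$ is asymptotic to $e^{hL}/hL$, and so is the number of those lying in the principal stratum.
\end{thm}

Our aim is to find the counterpart of both assertions for $\out$. A fully irreducible $\vphi\in\out$ with stretch factor $\lam(\vphi)$ translates by $\log\lam(\vphi)$ along its axes in the Outer space $CV_r$. Since the axis need not be unique, we follow \cite{KP} and count conjugacy classes. Let $\fN_r(L)$ be the number of conjugacy classes of fully irreducible $\vphi\in\out$ with $\log\lam(\vphi)\le L$.

Algom-Kfir, Kapovich, and Pfaff \cite{AKP} stratified the axes by the ideal Whitehead graph $IW(\vphi)$ of Handel and Mosher \cite{HM}. They proposed as the principal stratum the one whose graph consists of $2r-3$ triangles. They proved a stability theorem for it, and more generally for the \emph{dominant} strata, whose graphs are unions of complete graphs with index sum $\frac32-r$. Kapovich, Maher, Pfaff, and Taylor \cite{KMPT} used this stability to show that, for suitable random walks, $IW(\vphi)$ is a union of triangles with probability tending to $1$.

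Much less is in the literature about counting by length. Hull and Kapovich \cite{HK} predicted double exponential growth, and the best published estimate that we know is the following.

\begin{thm}[Kapovich--Pfaff \cite{KP}]
For each $r\ge3$ there are $a,b,c>1$ such that $c^{e^L}\le\fN_r(L)\le a^{b^L}$ for all large $L$.
\end{thm}

These bounds give no information about how the classes are distributed among the strata. We show that a single stratum contains almost all of them.

\begin{df}[The graph $\mG_r$, almost every class]
Let $\mG_3$ be the disjoint union of two triangles. For $r\ge4$, let $\mG_r$ be the disjoint union of $r-1$ triangles and one cycle of length $r-1$. A property holds for \emph{almost every} class of length at most $L$ if the proportion of the $\fN_r(L)$ classes having it tends to $1$ as $L\to\infty$.
\end{df}

\begin{thmA}
Let $r\ge3$ and $F_r=\gen{x_1,\dots,x_r}$. Almost every conjugacy class $[\vphi]$ of fully irreducibles of length at most $L$ has the following properties.
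\begin{enumerate}[label=(\alph*)]
\item It is represented by an automorphism
\[
x_1\mapsto x_2\mapsto\cdots\mapsto x_r\mapsto W\,x_1^{\pm1}x_2^k\,W^{-1},\qquad W\in\gen{x_2,x_3},\quad k\in\mathbb Z.
\]
\item It is ageometric, and $IW(\vphi)\cong\mG_r$.
\end{enumerate}
\end{thmA}

Theorem A is proved together with an asymptotic formula.

\begin{thmB}
Let $r\ge3$. Put $X=e^L$ and define $\omega>0$ by $\omega e^\omega=X^{r-1/2}$. Then, as $L\to\infty$,
\[
\fN_r(L)\ \sim\ \frac{X^{r+1}}{\omega^2}\,\exp\Big(\frac{\omega\,X^{r-1}}{X+1}\Big).
\]
\end{thmB}

The symbol $\sim$ means that the ratio of the two sides, and not just of their logarithms, tends to $1$. Growth rates alone cannot single out the generic stratum: for $r\ge4$ another stratum contains at least $e^{-3rL}\,\fN_r(L)$ classes (Example~\ref{e:second}).

\begin{corC}
Let $r\ge3$. Almost every class $[\vphi]$ of length at most $L$ has index sum $2-r$. In particular it is not principal, not dominant, and not a lone axis class. Moreover, every point of $CV_r$ on every axis of $\vphi$ contains a loop of length at most $8e^{-(r-3/2)L}$.
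\end{corC}

In ranks $3$ and $4$ the generic stratum lies in the principal basin of \cite{AKP}. For $r\ge5$ it does not, so counting and the random walks of \cite{KMPT} select different strata.

\begin{qst}
How many classes of length at most $L$ lie in the principal stratum?
\end{qst}

The formula in Theorem B has a simple source. The word $W$ describes a path of length about $X^{r-1}/(X+1)$ in a barbell whose bar has length $1$ and whose circles have lengths about $2X^{-r}$ and $2X^{1-r}$. The volume entropy of this barbell is about $\omega$. In \S\ref{s:shift} and \S\ref{s:typical} we count the automorphisms in Theorem A(a), compute their ideal Whitehead graphs, and decide when two are conjugate. The main work is to show that all other classes together are negligible. In \S\ref{s:fold} we count fold lines and find that almost every class has a nearly extremal metric graph. In \S\ref{s:normal} we convert this approximate information into an exact normal form. We then bound $W$, with additive error $o(1/\omega)$, by using the self-similarity of the attracting tree.

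Several ingredients have antecedents. Automorphisms that shift a basis and insert a long word appear in \cite{HK,KP}. Counting closed geodesics through their discretizations is a method of \cite{EM}. Lemma~\ref{l:chain} is a quantitative form of the argument with chains of short subgraphs in \cite{Bes}. The homological test for irreducibility is that of \cite{GS}, and our exclusion of Nielsen paths is a simple case of the long turn method of \cite{CL} and \cite[\S4]{AKP}.

\section{Background \& Definitions}

Throughout, $r\ge3$ is fixed, implied constants depend only on $r$, and $X=e^L$ is large. For $z>0$, let $\Omega(z)$ be the positive solution of $\Omega e^\Omega=z$. Thus $d\Omega/d\log z=\Omega/(1+\Omega)$. We write
\[
\omega=\Omega(X^{r-1/2}),\quad M=X^{r-2},\quad Y=\frac{X^{r-1}}{X+1},\quad \eta=X^{-1/6},\quad P=\frac{X^{r+1}}{\omega^2}\,e^{\omega Y}.
\]
Note that $\omega\sim(r-\frac12)\log X$. A set is \emph{negligible} if it has $o(P)$ elements. Since $Y\ge M-M/X$, a set with at most $\exp(\omega M-c\eta M)$ elements is negligible, for any fixed $c>0$.

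\subsection{Graphs}

A \emph{graph} is a finite connected metric graph without vertices of valence one. Unless we subdivide, vertices have valence at least $3$, so a graph of rank at most $r$ has fewer than $3r$ edges. Subgraphs may be disconnected and may have vertices of valence one. A \emph{barbell} consists of two disjoint circles joined by an arc, its \emph{bar}. We write $\vol\G$ for the total length of $\G$, which we do not normalize, and $\sys\G$ for the length of its shortest loop.

Let $\G$ be marked by $F_r$. We write $\ell_\G(g)$ for the length of the immersed loop representing $g\in F_r$. For a nontrivial finitely generated $K\le F_r$, let $\G_K$ be the core of the corresponding cover, and put $\vol_\G(K)=\vol\G_K$. If there is a $C$-Lipschitz change of marking $\G\to\G'$, then $\vol_{\G'}(K)\le C\vol_\G(K)$, because the image of a $K$-invariant subtree contains the minimal one.

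\begin{df}[The invariant $\nu$]
Let $\nu(\G)$ be the least volume of a connected subgraph of rank $2$. For marked graphs it is the minimum of $\vol_\G(K)$ over subgroups $K$ of rank $2$, so it depends continuously on $\G$.
\end{df}

\subsection{Train tracks, Nielsen paths \& Whitehead graphs}\label{ss:tt}

We use the terminology of \cite[\S2]{AKP}. A fully irreducible $\vphi$ has an expanding irreducible train track representative $f\colon\G\to\G$ \cite{BH}. In its \emph{eigenmetric}, any such $f$ stretches legal paths by $\lam=\lam(\vphi)$. Every Lipschitz representative of $\vphi$ has Lipschitz constant at least $\lam$.

If $f$ has a periodic Nielsen path (PNP), then it has one of the form $\bar\rho_1\rho_2$, where $\rho_1,\rho_2$ are nontrivial legal paths whose initial directions form an illegal turn \cite[Lemma 3.4]{BH}. If $n$ is its period, then $f^n(\rho_i)$ ends with $\rho_i$. Iterating, we see that each $\rho_i$ is a subpath of $f^N(E)$ for some edge $E$ and some $N\ge1$.

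If $f$ has no PNP, then $\vphi$ is \emph{ageometric}. In that case $IW(\vphi)$ is a disjoint union of graphs, one for each periodic vertex with at least three periodic directions. The vertices of this graph are those directions, and its edges are the turns between them that are taken by some $f^N(E)$. A component with $n$ vertices contributes $1-n/2$ to the \emph{index sum}.

\subsection{Fold lines \& the attracting tree}

We shall use the following standard facts about a fully irreducible $\vphi$; see \cite{BFH97,GJLL,HM} and \cite[\S2.3]{AKP}.

\begin{enumerate}[label=(F\arabic*)]
\item A Stallings fold decomposition of a train track representative gives a \emph{periodic fold line}, or \emph{axis}. This is a continuous family of marked graphs $\G_t$, $t\in\mathbb R$, with $\vol\G_t=e^{-t}$ and with compatible piecewise isometric folding maps $\G_s\to\G_t$ for $s\le t$. There is a homothety $\G_{t+\log\lam}\to\G_t$ of ratio $\lam$ whose composition with the folding map represents $\vphi$.
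\item The attracting tree $T$ of $\vphi$ is unique up to scale and has trivial arc stabilizers. Primitive elements are hyperbolic in $T$. We write $\|g\|$ for translation length in $T$. For each automorphism $\Phi\in\vphi$ there is a homothety $H$ of $T$, of ratio $\lam$, with $Hg=\Phi(g)H$ for all $g$.
\item The \emph{leaves} of the attracting lamination are realized as lines in $T$, where $H$ permutes them, and as lines in each $\widetilde\G_t$, where they cover every edge. Call an equivariant map $\sigma\colon\widetilde\G\to T$ \emph{adapted} if it is $1$-Lipschitz and isometric on each leaf. For a suitable scaling of $T$ there are adapted maps $\widetilde\G_t\to T$ compatible with the folding maps. For a train track with its eigenmetric, the adapted map is isometric on all legal paths.
\item (Bounded backtracking, \cite[Lemma 3.1]{BFH97}.) If $\sigma\colon\widetilde\G\to T$ is equivariant and $1$-Lipschitz, then $\sigma([y,y'])$ lies within $\vol\G$ of $[\sigma y,\sigma y']$.
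\end{enumerate}

\begin{df}[Models]
A \emph{model} for $\vphi$ is a marked graph on which $\vphi$ has a $\lam(\vphi)$-Lipschitz representative.
\end{df}

Each $\G_t$ is a model. So is any graph through which $\G_t\to\G_{t+\log\lam}$ factors by $1$-Lipschitz changes of marking.

\begin{lem}\label{l:overlap}
Let $\sigma\colon\widetilde\G\to T$ be adapted, let $\xi\subset\widetilde\G$ be a leaf or a segment of a leaf, and let $S\subset\widetilde\G$ be a closed subtree. If $y\in\xi$ and $\sigma(y)\in\sigma(S)$, then $y$ is within $\vol\G$ of the nearest point projection of $S$ to $\xi$.
\end{lem}

\begin{proof}
Choose $y'\in S$ with $\sigma y'=\sigma y$. The projection $y''$ of $y'$ to $\xi$ lies on $[y,y']$. By (F4), $d(y,y'')=d(\sigma y,\sigma y'')\le\vol\G$.
\end{proof}

The projection in Lemma~\ref{l:overlap} is either $S\cap\xi$ or a single point. The shortest segment between two disjoint closed subtrees is called their \emph{bridge}.

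\begin{lem}\label{l:pingpong}
Suppose $G\le F_r$ acts freely and cocompactly on a simplicial subtree $S\subset T$. Let $x$ be hyperbolic with axis $A$ disjoint from $S$, and let $E$ be the bridge. Form a graph by joining $S/G$ to the circle $A/\gen{x}$ with a copy of $E$. Then the universal cover of this graph embeds isometrically and $\gen{G,x}$-equivariantly in $T$.
\end{lem}

\begin{proof}
The natural map to $T$ is isometric on edges and locally injective.
\end{proof}

\section{Shift automorphisms}\label{s:shift}

\begin{df}[Triples]
A \emph{triple} $\tau=(\veps,k,W)$ consists of a sign $\veps$, an integer $k\ne0$, and a reduced word $W$ in $x_2,\dots,x_r$. Its \emph{shift automorphism} is
\[
\Phi_\tau\colon\quad x_1\mapsto x_2\mapsto\cdots\mapsto x_r\mapsto WuW^{-1},\qquad u=x_1^\veps x_2^k.
\]
We write $\vphi_\tau$ for the outer class and put $x_i=\Phi_\tau^{i-1}(x_1)$ for all $i\in\mathbb Z$.
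\end{df}

In the basis $x_1^{-1},\dots,x_r^{-1}$, the same automorphism is given by the \emph{dual} triple $\tau^*=(\veps,k,\check Wx_2^k)$, where $\check W$ is obtained from $W$ by negating all exponents. So $\vphi_{\tau^*}$ is conjugate to $\vphi_\tau$. We have $\tau^{**}=\tau$, and $\tau^*\ne\tau$ unless $W\in\gen{x_2}$.

\begin{df}[Weights]
Suppose $|k|\le X^{r-1}/2$, and put $\alpha=2/(X^r-|k|X)$, so that $2X^{-r}\le\alpha\le4X^{-r}$. The \emph{weight} $\wt(W)$ is the sum, over the syllables of $W$, of
\[
\wt(x_2^n)=\alpha|n|,\qquad \wt(x_3^n)=2+X\alpha|n|,\qquad \wt(x_j^n)=X+X^{-r}|n|\quad(j\ge4).
\]
Let $\mT(y)$ be the set of triples with $|k|\le X^{r-1}/2$ and $\wt(W)\le y$.
\end{df}

The weights of $\tau$ and $\tau^*$ differ by at most $\alpha|k|\le2/X$.

\begin{df}[Typical triples]\label{d:typical}
A triple is \emph{typical} if $3\le|k|\le X^{3/2}$ and
\begin{equation}\label{e:alt}
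W=x_2^{p_0}x_3^{q_1}x_2^{p_1}\cdots x_3^{q_m}x_2^{p_m}
\end{equation}
with all exponents nonzero, $m\ge1$, $\min(|p_0|,|p_m|)>2X^{3/2}$, and $\max_i|p_i|\ge X^{r-1/2}$.
\end{df}

\begin{prop}\label{p:count}
If $y=Y+O(1)$, then $\#\mT(y)\sim2e^{\omega(y-Y)}P$, and the proportion of typical triples in $\mT(y)$ tends to $1$.
\end{prop}

\begin{proof}
For each $k$ put
\[
z=\frac{2}{\alpha\sqrt X}=X^{r-1/2}\big(1-|k|X^{1-r}\big),\qquad\theta=\Omega(z).
\]
Then $\frac12|k|X^{1-r}\le\omega-\theta\le1$, and $\omega-\theta\sim|k|X^{1-r}$ uniformly for $|k|\le X^{3/2}$. Since $y\sim M$,
\[
\sum_ke^{\theta y}\sim e^{\omega y}\sum_{k\ne0}e^{-|k|/X}\sim2Xe^{\omega y},
\]
and the terms with $|k|<3$ or $|k|>X^{3/2}$ contribute $o(Xe^{\omega y})$. It therefore suffices to show, uniformly in $k$, that the number of words of weight at most $y$ is asymptotic to
\begin{equation}\label{e:words}
\sqrt X\,z\,e^{\theta y}/(2\omega^2),
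\end{equation}
and that almost all of them satisfy the conditions on $W$ in Definition~\ref{d:typical}.

We first count the words \eqref{e:alt} with nonzero exponents. For fixed $m$ and $n=2m+1$, they are the points of $(\mathbb Z\setminus\{0\})^n$ in the polytope
\[
\alpha\sum|p_i|+X\alpha\sum|q_i|\le y-2m,
\]
whose volume is $\sqrt X\,(z(y+1-n))^n/n!$. Each point of $(\mathbb Z\setminus\{0\})^n$ is the vertex farthest from the origin of exactly one unit lattice cube. The left side varies by at most $nX\alpha=O(1/X)$ on such a cube. So the number of these words lies between $\sqrt X\,Q(y-O(1/X))$ and $\sqrt X\,Q(y)$, where, with $\mu_n=\theta(y+1-n)$,
\[
Q(y)=\sum_{\substack{n\le y+1\\ n\text{ odd}}}\frac{(z(y+1-n))^n}{n!}=e^{\theta(y+1)}\sum_{\substack{n\le y+1\\ n\text{ odd}}}e^{-\mu_n}\frac{\mu_n^n}{n!}.
\]
Put $n_0=\theta(y+1)/(1+\theta)\sim M$, so that $\mu_n-n=(1+\theta)(n_0-n)$. By Stirling's formula, the $n$th term of the last sum is $(1+O(1/n))(2\pi n)^{-1/2}e^{-n\psi(\mu_n/n)}$, where $\psi(s)=s-1-\log s$. Since $\theta=O(\log n_0)$, this is uniformly asymptotic to
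\[
(2\pi n_0)^{-1/2}\exp\big(-(1+\theta)^2(n-n_0)^2/(2n_0)\big)
\]
for $|n-n_0|\le n_0^{3/5}$. For the other $n$ it is $O(\exp(-cn_0^{1/5}))$ with $c>0$ fixed. The sum over odd $n$ is thus asymptotic to $1/(2+2\theta)$. As $e^\theta=z/\theta$ and $\theta\sim\omega$, we obtain \eqref{e:words}.

It remains to bound the number of words that fail a condition. A set of words of weight at most $y$ has at most $e^{\theta y}\sum e^{-\theta\wt(W)}$ elements, so it is enough to show that this sum is $O(X^{r-1/2})$ in each case. The sums $Z_j=\sum_{n\ne0}e^{-\theta\wt(x_j^n)}$ satisfy
\[
Z_2\le\frac2{\theta\alpha},\qquad Z_3\le\frac{2e^{-2\theta}}{\theta X\alpha}=\frac{\theta\alpha}2,\qquad Z_j\le e^{-X}\quad(j\ge4).
\]
In particular $Z_2Z_3\le1$. There are only $X^{O(1)}$ powers of $x_2$ of weight at most $y$, and we ignore them. Every other word in $x_2,x_3$ has the form \eqref{e:alt} with $1\le m\le y$, where now $p_0$ and $p_m$ may vanish. Those with $\min(|p_0|,|p_m|)\le2X^{3/2}$ contribute $O(yX^{3/2})$. Those with all $|p_i|<X^{r-1/2}$ contribute at most $\sum_m(3X^{r-1/2})^{m+1}Z_3^m=O(X^{r-1/2})$. Finally, all words in $x_2,x_3$ of weight at most $y$ together contribute $X^{O(1)}$. Hence the words containing some $x_j$ with $j\ge4$ contribute at most $\sum_{s\ge1}X^{O(s)}e^{-sX}=o(1)$.
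\end{proof}

\section{Whitehead graphs \& rigidity of typical triples}\label{s:typical}

\begin{df}[The star]\label{d:star}
The \emph{star} is the graph with a central vertex $o$, edges $s_i$ from $o$ to $v_i$, and loops $a_i$ at $v_i$, for $1\le i\le r$. It is marked by $x_i=s_ia_i\bar s_i$. Given a typical $\tau$, write the reduced path representing $WuW^{-1}$ as $w\gamma\bar w$ with $\gamma$ cyclically reduced. Define a representative $f$ of $\vphi_\tau$ by
\[
f(s_i)=s_{i+1},\quad f(a_i)=a_{i+1}\quad(i<r),\qquad f(s_r)=w,\quad f(a_r)=\gamma.
\]
\end{df}

Explicitly,
\[
w=s_2a_2^{p_0}\bar s_2\,s_3a_3^{q_1}\bar s_3\cdots s_3a_3^{q_m}\bar s_3\,s_2a_2^{p}.
\]
Put $\delta=\bar s_2s_1a_1^\veps\bar s_1s_2$. If $kp_m<0$, then $p=p_m$ and $\gamma=\delta a_2^k$. If $kp_m>0$, then $p=p_m-k$ and $\gamma=a_2^k\delta$.

\begin{prop}\label{p:IW}
If $\tau$ is typical, then $\vphi_\tau$ is an ageometric fully irreducible, $f$ is a train track representative, and $IW(\vphi_\tau)\cong\mG_r$. If also $\wt(W)\le Y-2/X$, then $\lam(\vphi_\tau)\le X$.
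\end{prop}

\begin{proof}
The characteristic polynomial of $\vphi_\tau$ on homology is $t^r-kt-\veps$. As $|k|\ge3$, Rouch\'e's theorem shows that exactly one root lies in the closed unit disc. Suppose a power of $\vphi_\tau$ preserved a proper free factor up to conjugacy. Its characteristic polynomial would then be a product of two nonconstant monic integer polynomials with constant terms $\pm1$. One of these would have all its roots outside the closed unit disc, which is impossible. So $\vphi_\tau$ is fully irreducible.

The map $Df$ sends the three directions at $v_i$ bijectively to those at $v_{i+1}$ for $i<r$, and those at $v_r$ bijectively to those at $v_2$. At $o$ it acts by $s_1\mapsto s_2\mapsto\cdots\mapsto s_r\mapsto s_2$. Hence the only nondegenerate illegal turn is $\{s_1,s_r\}$. The turns at $o$ taken by images of edges are $\{s_1,s_2\}$ and $\{s_2,s_3\}$, so $f$ is a train track map. It is irreducible and expanding because $f(s_r)$ crosses $a_2$ and $f(a_r)$ crosses $s_1$ and $a_1$.

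Suppose $\rho=\bar\rho_1\rho_2$ is a PNP as in \S\ref{ss:tt}, with $\rho_1$ starting along $s_1$ and $\rho_2$ along $s_r$. In any $f^N(E)$ with $N\ge1$, the edge $s_1$ is followed by $a_1^{\pm1}\bar s_1$. So $f(\rho_1)$ and $f(\rho_2)$ are initial segments of legal paths beginning with $s_2a_2^{\pm1}\bar s_2$ and $s_2a_2^{p_0}$. Since $|p_0|\ge2$, these two paths separate at $v_2$, where no nondegenerate turn is illegal. Thus $f(\rho)$ tightens to a legal path, and no iterate of it can be $\rho$. So there is no PNP.

The periodic vertices are $o,v_2,\dots,v_r$. The path $s_2a_2^{p_0}\bar s_2$ takes all three turns at $v_2$, so each of $v_2,\dots,v_r$ contributes a triangle. The periodic directions at $o$ are $s_2,\dots,s_r$, and the taken turns between them form the $Df$-orbit of $\{s_2,s_3\}$. So $o$ contributes a cycle of length $r-1$ if $r\ge4$, and nothing if $r=3$.

For the last assertion, give $s_i$ length $X^{i-2}/(1+X)$ and $a_i$ length $\alpha'X^{i-2}$, where $\alpha'=2/(X^r-|k|X-1)$. Then $\ell(\gamma)=X\ell(a_r)$ and
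\[
\ell(w)\le(\alpha'/\alpha)\wt(W)+\ell(s_2)\le(1+3X^{-r})(Y-2/X)+1/X\le Y=X\ell(s_r).
\]
So $f$ can be taken to be $X$-Lipschitz.
\end{proof}

Let $A_i$ be the axis of $x_i$ in the attracting tree $T$ of $\vphi_\tau$. Since $\{s_1,s_2\}$, $\{s_2,s_3\}$, and all turns at the $v_i$ are legal, (F3) shows that a typical triple has the following property for $i=2$. It then holds for all $i$, by applying $H$.
\begin{equation}\label{e:feet}
\text{The bridges from $A_i$ to $A_{i-1}$ and from $A_i$ to $A_{i+1}$ start at the same point.}
\end{equation}

\begin{lem}\label{l:short}
Let $\tau$ be typical with $\lam(\vphi_\tau)\le X$, and let $\G$ be any marked graph with an adapted map $\sigma\colon\widetilde\G\to T$. Then $\ell_\G(x_i)\le8X^{3/2-r}\vol\G$ for some $i\in\mathbb Z$.
\end{lem}

\begin{proof}
Let $V=\vol\G$ and $N=\lceil X^{r-1/2}/2\rceil$. The leaf segment $f(s_r)$ contains $a_2^{\pm N}$. So some leaf in $T$ shares a segment of length $N\|x_2\|$ with $A_2$. Applying powers of $H$ gives the corresponding statement for every $x_i$. Choose $i$ with $4V/N<\|x_i\|\le4XV/N$, and let $\xi\subset\widetilde\G$ be such a leaf for $x_i$.

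There is a segment $J\subset\xi$ of length $(N-1)\|x_i\|>2V$ with $\sigma(J)\subset A_i\cap\sigma(x_i\xi)$. By Lemma~\ref{l:overlap}, all of $J$ is within $V$ of the projection of $x_i\xi$ to $\xi$. This projection is therefore not a point, so it equals $\xi\cap x_i\xi$, and it contains some $y\in J$. Both $y$ and $x_i^{-1}y$ lie on $\xi$, and $\sigma y\in A_i$. Hence $\ell_\G(x_i)\le d(y,x_i^{-1}y)=\|x_i\|\le4XV/N$.
\end{proof}

\begin{prop}\label{p:rigid}
Let $\tau,\tau'$ be typical. If $\vphi_\tau$ and $\vphi_{\tau'}$ are conjugate and have stretch factor at most $X$, then $\tau'\in\{\tau,\tau^*\}$.
\end{prop}

\begin{proof}
Put $\Phi=\Phi_\tau$. There are $\Phi'\in\vphi_\tau$ and a basis $x_1',\dots,x_r'$ in which $\Phi'$ is given by $\tau'=(\veps',k',W')$. Both sequences $(x_i)$ and $(x_i')$ satisfy \eqref{e:feet} in $T$.

Let $\G$ be the star of $\tau$ with its eigenmetric. The volumes of the subgraphs $s_j\cup a_j$ form a geometric progression of ratio $\lam\le X$. An immersed loop that is not contained in some $a_j$ covers two of these subgraphs, so it has length at least $\vol\G/(rX^{r-2})$. By Lemma~\ref{l:short} applied to $\tau'$, some $x_i'$ is shorter than this. Being primitive, it is conjugate to some $x_j^{\pm1}$.

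Shift the indices of $(x_i')$, and if necessary invert all the $x_i'$ and replace $\tau'$ by its dual. This preserves \eqref{e:feet}, and now $x_i'$ is conjugate to $x_i$ for all $i$. Passing to homology gives $(\veps',k')=(\veps,k)$. After conjugating the second basis and $\Phi'$ by an element of $F_r$, we have $x_1'=x_1$ and $x_2'=gx_2g^{-1}$, where $g$ neither begins with $x_1^{\pm1}$ nor ends with $x_2^{\pm1}$. The cyclically reduced words $x_1^\veps gx_2^kg^{-1}$ and $x_1^\veps x_2^k$ are both conjugate to $x_{r+1}$, so $g=1$.

The inner automorphism $\Phi'\Phi^{-1}$ now fixes $x_2$, so it is conjugation by some $x_2^n$, and $x_3'=x_2^nx_3x_2^{-n}$. By \eqref{e:feet}, $n=0$. Thus $\Phi'=\Phi$ and the bases agree. Finally, $W^{-1}W'$ commutes with $u$ and lies in $\gen{x_2,\dots,x_r}$, so $W'=W$.
\end{proof}

\section{Counting fold lines}\label{s:fold}

In this section and the next, $\vphi$ is an arbitrary fully irreducible with $\lam=\lam(\vphi)\le X$.

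\subsection{Short subgraphs of a model}

Let $\G$ be a model for $\vphi$. Call a nonempty subgraph $\Delta$ \emph{essential} if it has no vertex of valence one and all its components have rank at least $2$. Put $n(\Delta)=-\chi(\Delta)$. This is the sum of $(\text{valence}-2)/2$ over the vertices, so it increases strictly under proper inclusion of essential subgraphs. Let $\Delta^+$ be the union of $\Delta$ with the images in $\G$ of the cores $\G_{\vphi(B)}$, where $B$ ranges over the fundamental groups of the components of $\Delta$. It is again essential.

\begin{lem}\label{l:chain}
Let $\G$ be a model for $\vphi$ and $\Delta$ an essential subgraph.
\begin{enumerate}[label=(\alph*)]
\item $\vol\Delta^+\le(1+\lam)\vol\Delta$, and $n(\Delta^+)>n(\Delta)$ unless $\Delta=\G$.
\item $\vol\G\le(1+\lam)^{r-1-n(\Delta)}\vol\Delta$.
\item $\sys\G\ge X^{-2r}\vol\G$.
\end{enumerate}
\end{lem}

\begin{proof}
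The first inequality holds because $\vol_\G(\vphi(B))\le\lam\vol_\G(B)$. If $\Delta^+=\Delta$, then some power of $\vphi$ carries some $B$ into a conjugate of itself. Nested free factors of equal rank coincide, so full irreducibility forces $\Delta=\G$. This proves (a). Part (b) follows by iteration, since $n(\G)=r-1$.

Let $c$ be a shortest loop. It is embedded, hence primitive. The loops $c,\vphi(c),\dots,\vphi^r(c)$ are primitive and pairwise distinct up to orientation. Since $\G$ does not contain $r+1$ disjoint circles, their union has a component of rank at least $2$. So $\nu(\G)\le2X^r\sys\G$, and (c) follows from (b).
\end{proof}

\subsection{Counting paths}

Let $\mathsf p(\G,R)$ be the number of reduced edge paths in $\G$ of length at most $R$.

\begin{lem}\label{l:paths}
Let $\G$ be a graph of rank between $2$ and $r$, and let $\nu=\nu(\G)$.
\begin{enumerate}[label=(\alph*)]
\item $\mathsf p(\G,R)\le(C\nu/\sys\G)^{1+R/\nu}$, where $C=C(r)$.
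\item Suppose $\sys\G\ge X^{-2r}\vol\G$ and $D\le\vol\G$. Let $\mB\subset\G$ be a barbell with bar of length $b$ and circles of lengths $a,a'$. Suppose that every connected subgraph of volume less than $D$ has rank at most $1$ or has core $\mB$. Then
\[
\mathsf p(\G,R)\le e^{\Omega(z)R/b}\,X^{O(1+R/D)},\qquad z=2b/\sqrt{aa'}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Cut the path into pieces by repeatedly removing the shortest initial edge path of length at least $\nu$; the last piece may be shorter. There are at most $1+R/\nu$ pieces. A piece without its last edge spans a subgraph of rank at most $1$. There it is determined by its endpoints and a winding number. So each piece has $O(\nu/\sys\G)$ possibilities.

(b) Cut in the same way, with $D$ in place of $\nu$, and put $s=\Omega(z)/b$. It suffices to show that $\sum e^{-s\ell(\rho)}\le X^{O(1)}$, where $\rho$ runs over the possible pieces. Pieces that, without their last edge, span a subgraph of rank at most $1$ number $X^{O(1)}$. Any other piece consists of an initial and a terminal part, with $X^{O(1)}$ possibilities each, and between them at most $X^{2r}$ round trips in $\mB$. A round trip crosses the bar, winds around one circle, returns, and winds around the other. The sum of $e^{-s\ell}$ over all round trips is
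\[
e^{-2sb}\,\frac2{e^{sa}-1}\,\frac2{e^{sa'}-1}\le\frac{4e^{-2sb}}{s^2aa'}=1.\qedhere
\]
\end{proof}

\subsection{Slender models}

For a subgroup $K$ containing a hyperbolic element, let $T_K$ be its minimal subtree in $T$.

\begin{df}[Slender models]
Let $\G$ be a model for $\vphi$ with an adapted map $\sigma$ and a barbell $\mB\subset\G$ of volume $\nu$. A subgroup $K$ of rank at most $r$ containing a hyperbolic element is \emph{small} if $\vol_\G(K)\le X^{-1/2}\vol\G$ and $K$ meets each conjugate of $\pi_1\mB$ in a cyclic or trivial subgroup. The model is \emph{slender} if:
\begin{enumerate}[label=(S\arabic*)]
\item the circles of $\mB$ are $c_1$ and $c_2=\vphi(c_1)$, with $\ell(c_1)\le(2+O(\eta))\,\nu X^{-r}$;
\item $\vol\G\ge(1-O(\eta))M\nu$;
\item for each edge $E$ of $\widetilde\G$ and each small $K$, the length of $\sigma(E)\cap T_K$ is $O(\eta)\vol\G$.
\end{enumerate}
The implied constants are those produced by the next proof.
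\end{df}

\begin{prop}\label{p:slender}
The conjugacy classes of fully irreducibles with $\lam\le X$ that have no slender model form a negligible set.
\end{prop}

\begin{proof}
Choose a periodic fold line $(\G_t)$ for each class. We discard several negligible sets and construct a slender model for each remaining class.

\smallskip
\emph{Step 1: Codes.} Consider times $t_0<\dots<t_n=t_0+\log\lam$, with $n=O(\log X)$ and $t_i-t_{i-1}\le\frac12\log X$. The folding map $g_i\colon\G_{t_{i-1}}\to\G_{t_i}$ immerses each edge, by (F3). Its \emph{code} consists of the two labelled combinatorial graphs, the cell containing the image of each vertex, and the reduced edge paths obtained by extending the image of each edge to vertices at both ends. These paths have total length at most $\vol\G_{t_{i-1}}+6r\vol\G_{t_i}$. The code determines $g_i$ up to homotopy. So the $n$ codes, together with the graph isomorphism $\G_{t_n}\to\G_{t_0}$, determine the class of $\vphi$.

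When counting the codes of $g_i$ that arise from a given set of classes, we may treat as known both the metric of $\G_{t_i}$ up to scale and the lengths of the individual paths. This costs a factor $X^{O(1)}$, and an additive error $O(\vol\G_{t_i})$ in lengths. Indeed, rescale to volume one and divide the metrics into $X^{O(1)}$ cells on which edge lengths vary by at most $X^{-3r}$. In each cell fix one metric that actually arises, if there is one. By Lemma~\ref{l:chain}(c), a reduced edge path of length at most $X$ has $O(X^{2r+1})$ edges. Passing to the fixed metric therefore changes its length by less than $1$. We also record the integer part of each length.

Put
\[
\bar\nu(t)=\nu(\G_t)/\vol\G_t,\qquad\kappa=X^{1/5}/M.
\]
If $t_i-t_{i-1}\le1$ and $\bar\nu(t_i)\ge\kappa$, then $g_i$ has $X^{O(1/\kappa)}$ possible codes, by Lemma~\ref{l:paths}(a). Any $O(\log X)$ such steps together have
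\begin{equation}\label{e:cheap}
\exp\big(O(MX^{-1/5}\log^2X)\big)=e^{o(\eta M)}
\end{equation}
possible codes. In particular we may discard the classes with $\bar\nu>\kappa$ everywhere.

\smallskip
\emph{Step 2: There is only one expensive step.} Suppose $\bar\nu(t)\le\kappa$. Lemma~\ref{l:chain}(b) gives $1+\lam\ge X^{4/5}$. Let $\Delta\subset\G_t$ realize $\nu(\G_t)$, let $B=\pi_1\Delta$, and abbreviate $\vol_{\G_s}$ to $\vol_s$. By (F1), $\vol_t(\vphi(B))=\lam\vol_{t+\log\lam}(B)$. Applying Lemma~\ref{l:chain}(b) to $\Delta^+$ gives
\[
e^{-t}\le(1+X)^{r-3}\big(\kappa e^{-t}+X\vol_{t+\log\lam}(B)\big).
\]
Since $\vol_s(B)$ is nonincreasing in $s$,
\begin{equation}\label{e:stable}
(1-O(X^{-4/5}))\,e^{-t}/M\le\vol_s(B)\le\kappa e^{-t}\qquad(t\le s\le t+\log\lam).
\end{equation}

Put $D=X^{1/4}e^{-t}/M$ and let $t\le s\le t+\frac12\log\lam$. By Lemma~\ref{l:chain}(b), every essential subgraph $\Delta'\subset\G_s$ with $n(\Delta')\ge2$ has volume greater than $2D$. So $\G_s$ has at most one essential subgraph of volume less than $D$, and that subgraph has rank $2$. The image of $(\G_s)_B$ is such a subgraph. Its fundamental group is a free factor of rank $2$ containing $B$, so it equals $B$. Hence $\nu(\G_s)=\vol_s(B)$. By \eqref{e:stable}, $\bar\nu(s)>\kappa$ if in addition $s-t\ge d$, where $d=\log(2X^{1/5})$.

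Thus the closed set $\{\bar\nu\le\kappa\}$ has diameter less than $d$ in the circle $\mathbb R/(\log\lam)\mathbb Z$. This circle has length greater than $3d$, so the set lies in an arc $[t_0,t_0+d]$ and contains $t_0$. By continuity, $\bar\nu(t_0)=\kappa$. Put $t_1=t_0+d$. Then $\bar\nu\ge\kappa$ on $[t_1,t_0+\log\lam]$. We divide this interval into $O(\log X)$ steps of length at most $1$, to which \eqref{e:cheap} applies.

It remains to count the codes of $g_1$. From now on take $t=t_0$ in the definitions of $\Delta$, $B$, and $D$, and write $V=e^{-t_0}$, $\G'=\G_{t_1}$, $\nu=\nu(\G')$. Let $\mB\subset\G'$ be the subgraph realizing $\nu$. We have $\vol\G'=V/(2X^{1/5})$ and $V/\nu\le(1+O(X^{-4/5}))M$. The paths in the code have total length at most $(1+O(X^{-1/5}))V$.

\smallskip
\emph{Step 3: The shape of $\mB$.} If $\sys\G'\ge\nu X^{3/4-r}$, then Lemma~\ref{l:paths}(a) bounds the number of codes by $\exp((r-\frac34+o(1))M\log X)$. We discard these classes.

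Otherwise, let $c_1$ be a shortest loop of $\G'$ and $c_i=\vphi^{i-1}(c_1)$. The loops $c_1,\dots,c_r$ have total length at most $2X^{-1/4}\nu<\nu$. As they are primitive and distinct up to orientation, they are disjoint embedded circles. All edges outside them are therefore separating, and $\mB$ is a barbell on two of them, say $c_i$ and $c_j$. Its bar has length $b=(1-O(X^{-1/4}))\nu$.

The loop $c_{r+1}$ is none of these circles, so its image has volume at least $\nu$. It crosses each separating edge of its image at least twice. Hence, for $1\le l\le r$,
\begin{equation}\label{e:circles}
\ell(c_l)\ge X^{l-r-1}\ell(c_{r+1})\ge(2-4X^{-1/4})\,\nu X^{l-r-1}.
\end{equation}
It follows that
\begin{equation}\label{e:z}
z=\frac{2b}{\sqrt{\ell(c_i)\ell(c_j)}}\le(1+O(X^{-1/4}))\,X^{r+1-(i+j)/2}.
\end{equation}
Since $i+j\ge3$, we get $\Omega(z)\le\omega+O(X^{-1/4})$. By Step 2, Lemma~\ref{l:paths}(b) applies, with $V/D=MX^{-1/4}$. So for each fixed metric the number of codes is at most
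\[
\exp\big(\Omega(z)V/\nu+o(\eta M)\big).
\]
We may therefore discard the classes with $V/\nu\le(1-\eta)M$. We may also discard those with $z\le(1-\eta)X^{r-1/2}$, for which $\Omega(z)\le\omega-\eta/2$. For the remaining classes, \eqref{e:z} forces $\{i,j\}=\{1,2\}$. The lower bounds on $z$ and $\ell(c_2)$ then give $\ell(c_1)\le(2+O(\eta))\nu X^{-r}$.

\smallskip
\emph{Step 4: No long subpaths of low entropy.} Consider nontrivial subgroups $K$ of rank at most $r$, with $\vol_{\G'}(K)\le\vol\G'$, that meet each conjugate of $B$ in a cyclic or trivial subgroup. We discard the classes for which the $g_1$-image of some edge has a subpath of length $\eta V$ that lifts to such a core $\G'_K$.

To see that these classes are negligible, note that the immersion $\G'_K\to\G'$ is described by $O(1)$ reduced edge paths of length at most $\vol\G'$. By Lemma~\ref{l:paths}(a), it has $X^{O(MX^{-1/5})}$ possibilities. If $K$ is not cyclic, then $\nu(\G'_K)\ge D$, since a smaller core subgraph of rank $2$ would map into $\mB$. So the subpath, trimmed to start and end at vertices of $\G'$, has $X^{O(V/D)}$ possibilities, again by Lemma~\ref{l:paths}(a). If $K$ is cyclic, it has $X^{O(1)}$ possibilities. Removing the subpath from the code leaves $O(1)$ paths of total length at most $(1-\eta+O(X^{-1/5}))V$. As in Step 3, the total number of codes is at most $\exp((1-\eta)\omega M+o(\eta M))$.

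\smallskip
\emph{Step 5: The model.} Subdivide so that $g_1$ is simplicial. Perform Stallings folds \cite{St} between edges of $\Delta$ only, until the induced map to $\G'$ is locally injective on the image of $\Delta$. This factors $g_1$ as $\G_{t_0}\to\G\to\G'$. The graph $\G$ is covered by immersed leaves, so it has no vertex of valence one. It is a model, and it inherits an adapted map $\sigma$ from $\G'$. The core of the image of $\Delta$ in $\G$ maps isometrically onto $\mB$, and $(1-\kappa)V\le\vol\G\le V$. With Step 3 this gives (S1) and (S2).

Let $K$ be small for $\G$. Then $K$ is among the subgroups of Step 4. Let $S$ be its minimal subtree in $\widetilde\G'$, and let $\xi\subset\widetilde\G'$ be the image of an edge $E$ of $\widetilde\G$. Apart from a subset of length at most $\kappa V$ coming from $\Delta$, the edge $E$ is made of fewer than $3r$ edges of $\widetilde\G_{t_0}$. So $\xi\cap S$ has length at most $3r\eta V+\kappa V$. The image of $S$ in $T$ contains $T_K$. By Lemma~\ref{l:overlap} applied to $\G'$, the length of $\sigma(E)\cap T_K$ is at most $3r\eta V+\kappa V+2\vol\G'=O(\eta V)$. This is (S3).
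\end{proof}

\section{The normal form}\label{s:normal}

\begin{prop}\label{p:normal}
If $\vphi$ has a slender model, then $\vphi$ is conjugate to $\vphi_\tau$ for some $\tau\in\mT(Y+O(\eta))$.
\end{prop}

The proof occupies this section. Fix a slender model $\G$. By (S2) and Lemma~\ref{l:chain}(b), $\lam\ge(1-O(\eta))X$, and every essential subgraph $\Delta$ satisfies
\begin{equation}\label{e:lower}
\vol\Delta\ge(1-O(\eta))X^{n(\Delta)-1}\nu.
\end{equation}
Choose $x_1,x_2\in F_r$ representing $c_1,c_2$, with axes in $\widetilde\G$ joined by a lift of the bar of $\mB$. Let $\Phi\in\vphi$ be any automorphism with $\Phi(x_1)=x_2$. Put $x_i=\Phi^{i-1}(x_1)$, and let $c_i$ be the corresponding loop in $\G$.

\subsection{The basis}

\begin{lem}\label{l:basis}
The elements $x_1,\dots,x_r$ form a basis of $F_r$. In this basis $\Phi$ is the shift automorphism of a triple $(\veps,k,W)$ with $|k|=O(\eta)X^{r-1}$.
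\end{lem}

\begin{proof}
The loops $c_1,\dots,c_r$ have total length $O(\nu/X)$, so by \eqref{e:lower} they are disjoint embedded circles. Put $\Delta_1=c_1$, $\Delta_2=\mB$, and $\Delta_{j+1}=\Delta_j^+$ for $2\le j<r$. Lemma~\ref{l:chain}(a) and \eqref{e:lower} give
\[
n(\Delta_j)=j-1,\qquad\vol\Delta_j=(1+O(\eta))X^{j-2}\nu\qquad(2\le j\le r).
\]
In particular $\Delta_r=\G$. By induction $\Delta_j$ is connected and contains $c_1,\dots,c_j$. For $2\le j<r$ it is disjoint from $c_{j+1}$, since otherwise $\Delta_j\cup c_{j+1}$ would violate \eqref{e:lower}. Comparing ranks, $\Delta_{j+1}$ consists of $\Delta_j$, the circle $c_{j+1}$, and an arc $I_{j+1}$ joining them. This arc has length $(1+O(\eta))X^{j-1}\nu$. We write $I_2$ for the bar of $\mB$.

Let $\widetilde\Delta_j\subset\widetilde\G$ be the lift of $\Delta_j$ containing the axis of $x_1$, and let $G_j$ be its stabilizer. We claim that $G_j=\gen{x_1,\dots,x_j}$. This holds for $j\le2$; assume it for some $j$ with $2\le j<r$. The group $\Phi(G_j)$ is conjugate into the free factor $G_{j+1}$ and contains $x_2\in G_{j+1}$. Free factors are malnormal, so $\Phi(G_j)\le G_{j+1}$, and the axis of $x_{j+1}$ lies in $\widetilde\Delta_{j+1}$. Its distance from the axis of $x_j$ is at most
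\begin{equation}\label{e:bridge}
\tfrac12\ell_\G(x_jx_{j+1})\le\tfrac12X^{j-1}\ell_\G(x_1x_2)\le X^{j-1}\nu<2\ell(I_{j+1}).
\end{equation}
So the bridge between these axes crosses $I_{j+1}$ only once. The axis of $x_{j+1}$ is thus joined to $\widetilde\Delta_j$ by a lift of $I_{j+1}$, which proves the claim. Hence $x_1,\dots,x_r$ is a basis.

The loop $c_{r+1}$ is not one of $c_1,\dots,c_r$, and by (S1) its length is at most $(2+O(\eta))\nu$. If $j$ is least with $c_{r+1}\subset\Delta_j$, then $c_{r+1}$ crosses $I_j$ at least twice. So $j=2$ and there are exactly two crossings. Thus $x_{r+1}$ is conjugate to $x_1^lx_2^k$ with $lk\ne0$, and $|k|\,\ell(c_2)=O(\eta)\nu$. Since $\ell(c_2)\ge X^{1-r}\ell(c_{r+1})\ge X^{1-r}\nu$, we get the bound on $k$.

Finally, $x_2,\dots,x_{r+1}$ is a basis, so the reduced word $x_{r+1}$ contains exactly one letter $x_1^{\pm1}$ \cite[Lemma 3.2.1]{BFH00}. Write $x_{r+1}=Wx_1^\veps W'$ with $W,W'\in\gen{x_2,\dots,x_r}$. Comparing cyclic words gives $l=\veps$ and $W'W=x_2^k$.
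\end{proof}

\subsection{The configuration of axes in $T$}

Lengths in $\G$ are known only up to relative error $\eta$, which is far too coarse for Proposition~\ref{p:normal}. In $T$ they obey exact relations. Let $A_i$ and $A_u$ be the axes in $T$ of $x_i$ and of $u=x_1^\veps x_2^k$. We have $\|x_i\|=\lam^{i-1}\|x_1\|$, and
\[
\|u\|=\|x_{r+1}\|=\lam^r\|x_1\|>\|x_1\|+|k|\,\|x_2\|.
\]
So $A_1$ and $A_2$ are disjoint. Let $\beta_i$ be the bridge from $A_i$ to $A_{i+1}$, and $b_i=\lam^{i-1}b_1$ its length. Then $\beta_1\subset A_u$ and $\|u\|=2b_1+\|x_1\|+|k|\,\|x_2\|$. Hence $\|x_2\|/b_2=2/(\lam^r-|k|\lam-1)$. Since $(1-O(\eta))X\le\lam\le X$, this gives
\begin{equation}\label{e:lengths}
\|x_2\|\ge\alpha b_2,\qquad\|x_3\|\ge X\alpha b_2,\qquad X^{-r}b_2\le\|x_j\|=O(b_2/X)\quad(2\le j\le r+1).
\end{equation}
Let $S_j$ be the minimal subtree of $\gen{x_2,\dots,x_j}$ in $T$.

\begin{lem}\label{l:sticks}
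For $3\le j\le r$, the bridge $\beta_{j-1}$ meets $S_{j-1}$, and also each translate of $A_u$, in a set of length $O(\eta)b_{j-1}$.
\end{lem}

\begin{proof}
The arc $I_r$ is an edge of $\G$. Let $E$ be its lift at the end of the bridge in $\widetilde\G$ from the axis of $x_{r-1}$ to that of $x_r$. By \eqref{e:bridge}, this bridge has length at most $M\nu$, while $\ell(E)\ge(1-O(\eta))M\nu$. For $i\le r$, the map $\sigma$ sends the axis of $x_i$ to within $\ell(c_i)$ of $A_i$. So the endpoints of the segment $\sigma(E)$ are within $O(\eta)M\nu$ of $A_{r-1}$ and $A_r$, respectively. The groups $\gen{x_{r-1}}$ and $\gen{x_r}$ are small, so by (S3) these two axes overlap $\sigma(E)$ in length $O(\eta)M\nu$. Therefore $\beta_{r-1}$ and $\sigma(E)$ coincide outside a set of length $O(\eta)M\nu$. By (S3) again,
\[
\ell(\beta_{r-1}\cap T_K)=O(\eta)b_{r-1}\quad\text{for every small }K.
\]

The group $\gen{x_2,\dots,x_{r-1}}=\Phi(G_{r-2})$ is small: its volume is at most $X\vol\Delta_{r-2}=O(X^{r-3}\nu)$, and it meets conjugates of $\gen{x_1,x_2}$ in cyclic or trivial subgroups. Its minimal subtree contains $H^{r-j}S_{j-1}$. The conjugates of $\gen{\Phi^{r-j}(u)}$ are also small, having volume at most $3X^{r-3}\nu$. Applying $H^{j-r}$ gives the lemma.
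\end{proof}

Since $A_{j-1}\subset S_{j-1}$, Lemmas \ref{l:sticks} and \ref{l:pingpong} give the following description, by induction on $j$ for $3\le j\le r$. The bridge $E_j$ from $S_{j-1}$ to $A_j$ is a terminal segment of $\beta_{j-1}$, of length $(1-O(\eta))b_{j-1}$, and $E_3=\beta_2$. The tree $S_j$ is simplicial. The graph $\Sigma_j=S_j/\gen{x_2,\dots,x_j}$ is obtained from $\Sigma_{j-1}$ by attaching the circle $A_j/\gen{x_j}$ with the arc $E_j$.

\begin{lem}\label{l:fixed}
The automorphism $\Phi$ can be chosen so that $H$ fixes a point $o$ lying on all the bridges $\beta_i$. Then $d(o,A_i)=b_i/(1+\lam)$ for all $i$.
\end{lem}

\begin{proof}
The axis $A_{r+1}=WA_u$ meets $WA_2\subset S_r$, so $\beta_r\subset S_r$. Hence $\beta_r$ leaves $A_r$ along an $\gen{x_r}$-translate of $E_r$. Applying $H^{2-r}$, we see that the endpoints of $\beta_1$ and $\beta_2$ on $A_2$ differ by a power of $x_2$. We make them coincide by composing $\Phi$ with conjugation by a power of $x_2$. Everything proved so far applies to the new $\Phi$, since it still sends $x_1$ to $x_2$. Now $\beta_i=[v_i,v_{i+1}]$, with $v_i\in A_i$ and $Hv_i=v_{i+1}$.

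Let $o_i\in\beta_i$ be the point at distance $b_i/(1+\lam)$ from $v_i$. Then $Ho_i=o_{i+1}$ and $d(v_i,o_{i-1})=d(v_i,o_i)$. Write $\beta_{i-1}\cap\beta_i=[v_i,y_i]$. If this segment contains $o_i$ for some $i$, then $o_{i-1}=o_i$, and this is the required point.

Otherwise, for every $i$, the points $y_i,o_i,y_{i+1}$ are distinct and occur in this order along $\beta_i$. We show by induction that $E_j\supset[y_{j-1},v_j]$ for $3\le j\le r$, and that $\beta_j$ leaves $S_j$ at $y_j$. The inclusion holds for $j=3$. If it holds for $j$, then $y_j$ is an interior point of $E_j$ or equals $v_j$. So every direction of $S_j$ at $y_j$ runs along $\beta_{j-1}$ or $A_j$. The bridge $\beta_j$ continues from $y_j$ in none of these directions, so it leaves $S_j$ there. If $j<r$, this gives $E_{j+1}=[y_j,v_{j+1}]$, completing the induction. For $j=r$ it contradicts $\beta_r\subset S_r$.
\end{proof}

\subsection{The weight of $W$}

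\begin{proof}[Proof of Proposition \ref{p:normal}]
Choose $\Phi$ as in Lemma~\ref{l:fixed}, and let $(\veps,k,W)$ be its triple. Rescale $T$ so that $b_2=1$, and write $|g|=d(o,go)$. Since $o\in\beta_1\subset A_u$,
\begin{equation}\label{e:exact}
Y\ge\frac{\lam^{r-1}}{1+\lam}=d(o,A_{r+1})=d(W^{-1}o,A_u)=|W|-\ell(J),
\end{equation}
where $J=[o,W^{-1}o]\cap A_u$.

We first bound $\ell(J)$. Let $j_0\ge3$ be least with $W\in\gen{x_2,\dots,x_{j_0}}$. Then $J\subset S_{j_0}$, and $J$ projects to a reduced path in $\Sigma_{j_0}$. By Lemma~\ref{l:sticks}, each passage of this path along an arc $E_i$ has length $O(\eta)\lam^{i-3}$. If the path met two of the circles, it would run along all of $E_i$, where $i$ is the largest index of a circle it meets. So it meets at most one circle. It therefore consists of at most two embedded arcs in the forest $\bigcup E_i$, and possibly a path in one circle $A_i/\gen{x_i}$. The latter has length at most $\|u\|+\|x_i\|=O(1/X)$. Indeed, otherwise $u$ would commute with a conjugate of $x_i$, because arc stabilizers are trivial, and this is impossible in homology. Hence
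\begin{equation}\label{e:J}
\ell(J)=O(\eta)\lam^{j_0-3}.
\end{equation}

We next bound $|W|$ from below. The point $o$ lies in the interior of the bar of the barbell $\Sigma_3$. So for $U\in\gen{x_2,x_3}$, the length $|U|$ is a sum over syllables, in which $x_2^n$ contributes $2/(1+\lam)+|n|\,\|x_2\|$ and $x_3^n$ contributes $2\lam/(1+\lam)+|n|\,\|x_3\|$. The two kinds of syllable alternate, so \eqref{e:lengths} gives
\begin{equation}\label{e:U}
|U|\ge\wt(U)-2/(1+\lam).
\end{equation}
If $j_0=3$, then \eqref{e:exact}, \eqref{e:J}, and \eqref{e:U} give $\wt(W)\le Y+O(\eta)$.

Now let $j\ge4$, and let $\pi_j$ be the endpoint of $E_j$ in $S_{j-1}$. Since $d(o,\pi_j)+\ell(E_j)=d(o,A_j)\le b_{j-1}$, we have $d(o,\pi_j)=O(\eta)\lam^{j-3}$. Consider a reduced word $g=g_0x_j^{n_1}g_1\cdots x_j^{n_s}g_s$, where $s\ge1$, $g_i\in\gen{x_2,\dots,x_{j-1}}$, and $g_i\ne1$ for $0<i<s$. The structure of $\Sigma_j$ gives
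\begin{align*}
|g|&=d(o,g_0\pi_j)+\sum_{0<i<s}d(\pi_j,g_i\pi_j)+d(\pi_j,g_so)+\sum_{i=1}^s\big(2\ell(E_j)+|n_i|\,\|x_j\|\big)\\
&\ge\sum_{i=0}^s|g_i|+\sum_{i=1}^s\big((2-O(\eta))\lam^{j-3}+|n_i|X^{-r}\big).
\end{align*}
Apply this repeatedly to $W$, for $j=j_0,\dots,4$, and then apply \eqref{e:U} to the maximal subwords in $x_2,x_3$. Each syllable $x_j^n$ with $j\ge4$ contributes its weight plus a surplus of at least $\frac12\lam^{j-3}$. These surpluses absorb \eqref{e:J} and all but one of the errors $2/(1+\lam)$. So \eqref{e:exact} again gives $\wt(W)\le Y+O(\eta)$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorems A and B]
Call a conjugacy class \emph{typical} if it contains $\vphi_\tau$ for a typical $\tau\in\mT(Y-2/X)$. By Proposition~\ref{p:count}, there are $(2+o(1))P$ such triples. By Proposition~\ref{p:IW}, each defines a class that is counted by $\fN_r(L)$ and satisfies (a) and (b) of Theorem A. By Proposition~\ref{p:rigid}, a class arises from at most two of them. So there are at least $(1-o(1))P$ typical classes.

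Conversely, by Propositions \ref{p:slender} and \ref{p:normal}, all but $o(P)$ of the classes counted by $\fN_r(L)$ contain some $\vphi_\tau$ with $\tau,\tau^*\in\mT(Y+C\eta)$, where $C=C(r)$. Since $\omega\eta\to0$, Proposition~\ref{p:count} shows that this set has $(2+o(1))P$ elements. Only $o(P)$ of them satisfy $\tau=\tau^*$, as such triples are not typical. Hence $\fN_r(L)\le(1+o(1))P$.

Together the two bounds show that $\fN_r(L)\sim P$, which is Theorem B. They also show that almost every class is typical, which gives Theorem A.
\end{proof}

\begin{proof}[Proof of Corollary C]
The index sum of $\mG_r$ is $-\frac{r-1}2+\big(1-\frac{r-1}2\big)=2-r$, also when $r=3$. Principal and dominant classes have index sum $\frac32-r$ by definition, and ageometric lone axis classes have index sum $\frac32-r$ by \cite{MP}. The last assertion follows from Lemma~\ref{l:short} and (F3), since almost every class is typical.
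\end{proof}

\section{Examples}

\begin{ex}[Rank three]
For $r=3$ we have $Y=X-1+O(1/X)$ and $e^{-\omega}=\omega X^{-5/2}$. Theorem B becomes
\[
\fN_3(L)\sim\frac{X^{3/2}}{\omega}\,e^{\omega X},\qquad X=e^L,\quad\omega e^\omega=X^{5/2}.
\]
The generic ideal Whitehead graph consists of two triangles. This is the graph of the examples in \cite[\S6]{AKP}, which were built to show that the principal stratum is not open.
\end{ex}

\begin{ex}[A second stratum with the same growth rate]\label{e:second}
Let $r\ge4$, and let $\tau\in\mT(Y-3)$ be typical. Let $q$ be the least positive integer different from $1$, $|k|$, $|p_m-k|$, and all the $|p_i|$, so that $q\le Y$. Put $\tau'=(\veps,k,x_3^qW)$, and define $f$ for $\tau'$ as in Definition~\ref{d:star}.

In the metric used in Proposition~\ref{p:IW}, the length of $f(s_r)$ has grown by at most $2+O(1/X)$. So $\vphi_{\tau'}$ is a fully irreducible with stretch factor at most $X$. Now $Df(s_r)=s_3$, and the illegal turns are $\{s_1,s_{r-1}\}$ and its image $\{s_2,s_r\}$. Neither is taken, so $f$ is a train track map.

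If $f$ had a PNP, it would have one whose legs start along $s_2$ and $s_r$. In a leaf, $s_2$ is followed by $a_2^n\bar s_2$, where $|n|$ is one of the values excluded in the choice of $q$. So the images of the legs follow paths that separate at $v_3$. As in Proposition~\ref{p:IW}, this rules out PNPs. The periodic directions at $o$ are $s_3,\dots,s_r$. Thus $IW(\vphi_{\tau'})$ consists of $r-1$ triangles and, if $r\ge5$, a cycle of length $r-2$. It differs from $\mG_r$.

The proofs of Lemma~\ref{l:short} and Proposition~\ref{p:rigid} apply unchanged to the triples $\tau'$. By Proposition~\ref{p:count}, this stratum therefore contains at least $(1-o(1))e^{-3\omega}P$ classes of length at most $L$. For large $L$ this exceeds $e^{-3rL}\,\fN_r(L)$.
\end{ex}

\end{document}
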